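\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dist}{{\rm dist}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Fol}{{\rm Fol}}
\newcommand{\ddbar}{{\partial\overline\partial}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Kc}{\mathscr{K}}
\newcommand{\Lc}{\mathscr{L}}
\newcommand{\Oc}{\mathscr{O}}
\newcommand{\Uc}{\mathscr{U}}
\newcommand{\Wc}{\mathscr{W}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\P}{\mathbb{P}}
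\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Eb}{\mathbf{E}}

\title{Density of leaves and ergodicity for holomorphic foliations of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that in every dimension $k\geq 2$, most foliations by Riemann surfaces of large degree $d$ in $\P^k$ have all their leaves dense and are ergodic for the Lebesgue measure. The exceptions fill a proportion at most $\exp(-cd^{1/4})$ of the space of foliations. We also prove that for most foliations, all the positive harmonic currents, and so the averages along all the leaves, are asymptotically distributed like the Fubini-Study volume, up to a distortion which depends only on $k$.
\end{abstract}

\noindent
{\bf Classification AMS 2020:} 37F75, 32M25, 32U40, 60G15.

\bigskip
\noindent
{\bf Notation.} The dimension $k\geq 2$ is fixed. The open balls of center $0$ and radius $r$ in $\C^k$ and $\C^{k-1}$ are $\B_r$ and $\T_r$, and $B(z,r)$ is an open ball in a metric space. On any projective space, $\vol$ is the Fubini-Study volume of total mass 1. The Fubini-Study form of $\P^k$ is $\omega$. Probability and expectation are written $\Pb$ and $\Eb$. Unless otherwise stated, $c$ and $C$ are positive constants which depend only on $k$ and may change from line to line. A leaf is always a leaf of the regular part of the foliation.

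\section{Introduction} \label{intro}

The singular holomorphic foliations by Riemann surfaces of degree $d$ in $\P^k$ are given by the homogeneous polynomial vector fields of degree $d$ on $\C^{k+1}$, up to scalars and modulo multiples of the radial field. They form the projective space
$$\Fol_d:=\P H^0\big(\P^k,T\P^k\otimes \mathcal O(d-1)\big).$$
The unitary group $U(k+1)$ acts irreducibly on this space of sections, so $\Fol_d$ has a canonical Fubini-Study volume. A foliation is {\it minimal} if each of its leaves is dense. It is {\it ergodic} if each measurable union of leaves has zero or full Lebesgue measure. A classical problem is to decide whether a typical foliation has these two properties.

Hudai-Verenov \cite{HV} and Ilyashenko \cite{Ilyashenko} treated the foliations of $\P^2$ with an invariant line. Almost all of them are ergodic, and their leaves outside the line are dense. These foliations lie in a proper subvariety of $\Fol_d$. Loray-Rebelo \cite{LR} constructed, for all $k,d\geq 2$, a non-empty open set of minimal and ergodic foliations. It is obtained by perturbing special examples, and the method does not say how large it is. For Baire generic entire vector fields on $\C^2$, see Golenishcheva-Kutuzova and Kleptsyn \cite{GK}.

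One cannot hope for a statement valid almost everywhere in $\Fol_d$. Alvarez-Deroin \cite{AD} discovered an open set of foliations of degree 2 in $\P^2$ without any dense leaf, and Gehlawat \cite{Gehlawat} extended their result to every degree $d\geq 2$. So both behaviours occur on open sets, and the question is which one prevails.

We answer this question for large degrees, in all dimensions. The main result, Theorem \ref{th_main}, says that {\it there is an open set $\Uc_d\subset\Fol_d$ of minimal and ergodic foliations such that
$$\vol(\Fol_d\setminus\Uc_d)\leq \exp(-c\,d^{1/4})$$
for $d$ large enough}. In particular, these foliations have no exceptional minimal set in the sense of Camacho-Lins Neto-Sad \cite{CLS}.

The second part of the paper concerns the frequency with which the leaves visit a given region. Dinh-Nguy\^en-Sibony \cite{DNS1} proved a Birkhoff type theorem: for a generic foliation, an extremal positive harmonic current $T$ is the limit of the averages along $T$-almost every leaf. In $\P^2$, a generic foliation has only one such current of mass 1, by Forn\ae ss-Sibony \cite{FS2}, see also \cite{DNS2}. Deroin-Dupont-Kleptsyn \cite{DDK} showed that this current is singular with respect to the Lebesgue measure. Much less is known when $k\geq3$. We refer to Lequen \cite{Lequen} for foliations of $\P^3$ with an invariant plane, and to Dinh-Sibony \cite{DS} for open problems.

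For a foliation in $\Uc_d$, all the positive harmonic currents have full support. Theorem \ref{th_current} makes this uniform in the degree. {\it Outside a set of foliations whose volume tends to $0$, every limit $T$, as $d\to\infty$, of positive harmonic currents of mass $1$ satisfies
$$A^{-1}\vol(Y)^A\leq (T\wedge\omega)(Y)\leq A\,\vol(Y)^{1/2k}$$
for all Borel sets $Y\subset\P^k$, where $A$ depends only on $k$.} This yields bounds for the averages along every hyperbolic leaf. We do not prove unique ergodicity for $k\geq 3$, nor that $T$ is proportional to $\omega^{k-1}$.

Here is the plan of the proof. At scale $d^{-1/2}$, a random foliation looks like a Gaussian entire vector field on $\C^k$, as in Bleher-Shiffman-Zelditch \cite{BSZ}. We cover the space by cells of this size. In most cells the leaves bend in all complex directions, and the other cells form small clusters (Section \ref{section_gauss}). Combined with the maximum principle, this forces every leaf to pass near every point (Section \ref{section_distance}). We then add to the Gaussian field a term $e^{-Nx}V_*$, where $x$ is a coordinate and $V_*$ is a model with rich holonomy. For $N$ large, this term imposes the model on one side of a real hyperplane and is negligible on the other side. The key point is that all the leaves cross this hyperplane (Section \ref{section_entire}). Finally, an average over $U(k+1)$ turns an event of positive probability into one of probability close to 1 (Section \ref{section_main}).

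The idea of inserting a local model in a Gaussian field at a bounded cost comes from Nazarov-Sodin \cite{NS} and Gayet-Welschinger \cite{GW}. The additional difficulty here is that uncountably many leaves, which pass near singular points and depend chaotically on the field, must all reach the model.

\section{Leaves and holonomy} \label{section_holonomy}

This section contains no probability. It gives a criterion for minimality and ergodicity. Let $\Fc$ be a foliation by Riemann surfaces on $\P^k$ or $\C^k$ and let $E$ be its singular set, that is, the zero set of the local vector fields defining it. If $L$ is a leaf, $\overline L\setminus E$ is a union of leaves. We start with a standard maximum principle.

\begin{lemma} \label{lemma_max}
Assume that $E$ is discrete. Let $L$ be a leaf and $U$ a bounded open set in an affine chart which meets $\overline L$. Then $\partial U$ meets $\overline L$ and
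$$\sup_{\overline L\cap U}u\leq \max_{\overline L\cap\partial U}u$$
for every continuous plurisubharmonic function $u$ near $\overline U$. In particular, a leaf which meets a ball of an affine chart meets its boundary.
\end{lemma}
\proof
Put $v(w):=\|w\|^2+\sum_{q\in E\cap\overline U}\log\|w-q\|$. For $\epsilon>0$, the maximum of $u+\epsilon v$ on $\overline L\cap\overline U$ is attained at a regular point. The plaque through this point lies in $\overline L$, and $u+\epsilon v$ is strictly subharmonic on it. So the point is in $\partial U$. Letting $\epsilon\to0$, we get the inequality on $L\cap U$, and then on $\overline L\cap U$ by continuity. For the last assertion, apply the first one to a larger ball and use that $L$ is connected.
\endproof

Consider a holomorphic embedding of a neighbourhood of $\overline\T_4$, disjoint from $E$ and transverse to the leaves. We identify $\T_4$ with its image. Suppose that there are holonomy maps $h_1,\ldots,h_m$, each defined and injective near $\overline\T_4$ and given by a continuous family of paths in the leaves, such that
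\begin{equation} \label{eq_blender}
h_j(\overline\T_4)\subset\T_4,\qquad \max_{\overline\T_4}\|Dh_j\|<1\qquad\mbox{and}\qquad \overline\T_1\subset\bigcup_{j=1}^m h_j(\T_1).
\end{equation}
We then say that $\Fc$ has a {\it blender} with {\it core} $\T_1$. The name and the covering condition are borrowed from Bonatti-D\'iaz \cite{BonattiDiaz}.

The conditions \eqref{eq_blender} involve only a compact family of paths. They persist when the vector field is slightly perturbed near these paths. In the same way, if $K$ is a compact set of regular points whose leaves all meet the core, this property persists under perturbations which are small on a suitable compact set.

\begin{proposition} \label{prop_blender}
If $\Fc$ has a blender whose core meets every leaf, then $\Fc$ is minimal and ergodic.
\end{proposition}
\proof
Let $\lambda<1$ be a bound for the $\|Dh_j\|$. For every $n$, a point $y\in\T_1$ can be written $y=h_{j_1}\circ\cdots\circ h_{j_n}(y_n)$ with $y_n\in\T_1$. The same composition sends any $y'\in\T_1$ to a point at distance at most $2\lambda^n$ from $y$. So the closure of any leaf contains the core, hence all the leaves. This gives the minimality.

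Let $Y$ be a measurable union of leaves of positive measure. Each regular point has a small transversal which is sent into the core by a holonomy map. Therefore $Y':=Y\cap\T_1$ has positive measure in $\T_1$. We will show that $Y'$ contains a non-empty open set up to a null set. Since every leaf meets this open set, $Y$ will then have full measure near each regular point.

We use the method of Lasota-Yorke \cite{LY}. Choose smooth functions $\chi_j\geq0$ with compact support in $h_j(\T_1)$ such that $\sum\chi_j=1$ on $\overline\T_1$. For $\varphi\in L^1(\T_1)$, extended by zero, define on $\T_1$
$$\Lc\varphi:=\sum_j |\det Dh_j|^2\,(\chi_j\varphi)\circ h_j.$$
This operator is positive and preserves the integral, so it has norm 1 in $L^1$. It preserves the smooth functions with compact support in $\T_1$. For such a function and $s\geq1$, the chain rule and a change of variables give
$$\|D^s\Lc\varphi\|_{L^1}\leq\lambda^s\|D^s\varphi\|_{L^1}+C_s\sum_{i<s}\|D^i\varphi\|_{L^1}.$$
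By induction on $s$, we get $\limsup_n\|D^s\Lc^n\varphi\|_{L^1}\leq C_s'\|\varphi\|_{L^1}$. The constants $C_s,C'_s$ depend on the blender but not on $\varphi$.

For $s=2k-1$, this norm controls the Lipschitz constant. Hence there is a compact subset $\Kc$ of $L^1$, made of Lipschitz functions, which contains $\Lc^n\varphi$ for $n$ large whenever $\varphi$ is as above and $\|\varphi\|_{L^1}\leq 2\|{\bf 1}_{Y'}\|_{L^1}$. Approximating ${\bf 1}_{Y'}$ by such functions, we see that the distance from $\Lc^n{\bf 1}_{Y'}$ to $\Kc$ tends to 0. So a subsequence converges in $L^1$ to a continuous function $\psi$ of positive integral. Since $Y$ is a union of leaves, $\Lc^n{\bf 1}_{Y'}$ vanishes outside $Y'$. Thus $Y'$ contains almost every point of the open set $\{\psi>0\}$.
\endproof

We now construct the model. Write $w=(x,y)\in\C\times\C^{k-1}$ and denote by $\Pi^+$ and $\Pi^-$ the half-spaces $\{\Re x>0\}$ and $\{\Re x<0\}$.

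\begin{lemma} \label{lemma_model}
There is a polynomial vector field $V_*$ on $\C^k$ with the following properties.
\begin{enumerate}
\item Its first component is a polynomial $P(x)$ without zeros in $\{\Re x\geq-1\}$.
\item It has a blender with core $\{-1\}\times\T_1$, defined by paths in $\Pi^-$.
\item Each point of $\{-1\leq\Re x<0\}$ is joined to the core by a path contained in its leaf and in $\Pi^-$.
\end{enumerate}
\end{lemma}
\proof
Choose $b_1,\ldots,b_m\in\partial\T_3$ such that $\max_j\Re\langle y,b_j\rangle\geq2\|y\|$ for all $y$. Put $x_j:=-j-1$ and $P(x):=\prod(x-x_j)$. For $\epsilon>0$ small, let $V_*$ be the field with first component $P(x)$ associated with the equation
$$\frac{dy}{dx}=i\epsilon\sum_{j=1}^m\frac{y-b_j}{x-x_j}\cdot$$
Its solutions extend along all the paths which avoid the $x_j$. Take a loop in $\{\Re x\leq-1\}$, based at $-1$, with winding number 1 around $x_j$ and 0 around the other poles. Its holonomy $h_j$ is affine with linear part $e^{-2\pi\epsilon}{\rm id}$, and
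$$h_j(y)=y-2\pi\epsilon(y-b_j)+O(\epsilon^2)$$
on bounded sets. So $h_j$ is a contracting homothety with center $b_j+O(\epsilon)$. This gives the first two conditions in \eqref{eq_blender}. We also have
$$\|h_j^{-1}(y)\|^2=\|y\|^2+4\pi\epsilon\big(\|y\|^2-\Re\langle y,b_j\rangle\big)+O(\epsilon^2).$$
If $\|y\|\leq1/2$, this is less than 1. If $1/2\leq\|y\|\leq1$, the bracket is at most $-3/4$ for some $j$ and the same conclusion holds. This proves the covering condition.

For the last assertion, go to $x=-1$ along a segment and iterate $h_1$ until the point is in $\T_4$. The covering condition gives compositions $h_{j_1}\circ\cdots\circ h_{j_n}$ of any length which send a point of $\T_1$ to 0. For $n$ large, they send $\T_4$ into $\T_1$.
\endproof

\section{Gaussian vector fields} \label{section_gauss}

We describe the volume on $\Fol_d$ with Gaussian variables, and we show that the places where the leaves fail to bend are rare.

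Let $a=(a_{j,\alpha})$, with $0\leq j\leq k$ and $\alpha\in\N^k$, be independent complex variables of density $\pi^{-1}e^{-|\zeta|^2}$. For an integer $d\geq 2k$, define $F=(F_0,\ldots,F_k)$ by
$$F_j(Z):=\sum_{|\alpha|\leq d}a_{j,\alpha}\Big(\frac{d!}{(d-|\alpha|)!\,\alpha!}\Big)^{1/2}Z_0^{d-|\alpha|}Z_1^{\alpha_1}\cdots Z_k^{\alpha_k}.$$
We have $\Eb\big(F_j(Z)\overline{F_l(Z')}\big)=\delta_{jl}\langle Z,Z'\rangle^d$. So the law of $F$ is invariant under $U(k+1)$. The class of $F$ modulo radial fields is a standard Gaussian vector for an invariant Hermitian product. Hence the law of the associated foliation is the measure $\vol$ on $\Fol_d$. Its singular set is almost surely finite.

Let $X_d$ denote $\P^k$ with the Fubini-Study metric, rescaled so that
$$\dist([Z],[Z'])=\sqrt d\,\arccos|\langle Z,Z'\rangle|\quad\mbox{for } \|Z\|=\|Z'\|=1.$$
Its Riemannian volume is $\pi^kd^k/k!$. Distances and balls $B(z,r)$ will refer to this metric. For $\|Z\|=1$, let $|F|([Z])$ be the norm of the component of $F(Z)$ orthogonal to $Z$. Each $g\in U(k+1)$ gives an affine chart
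$$\kappa_g(w):=\big[g(1,w/\sqrt d)\big],\quad w\in\C^k.$$
In this chart, the foliation is defined by the polynomial vector field
$$V^g(w):=G'-G_0\,w/\sqrt d,\quad\mbox{where}\quad (G_0,G'):=g^{-1}F\big(g(1,w/\sqrt d)\big)\in\C\times\C^k.$$
All the $V^g$ have the same law as $V_d:=V^{\rm id}$. The $j$-th component of $V_d$ is
\begin{equation} \label{eq_Vd}
\sum_{|\alpha|\leq d}\Big(a_{j,\alpha}-a_{0,\alpha}\frac{w_j}{\sqrt d}\Big)\gamma_{d,\alpha}w^\alpha\quad\mbox{with}\quad\gamma_{d,\alpha}^2=\frac{d!}{(d-|\alpha|)!\,d^{|\alpha|}\,\alpha!}\leq\frac1{\alpha!}\cdot
\end{equation}
Almost surely, $V_d$ converges locally uniformly, as $d\to\infty$, to the entire vector field $V_\infty$ with components $\sum_\alpha a_{j,\alpha}w^\alpha/\sqrt{\alpha!}$.

It is convenient to allow the value $d=\infty$. In this case, $X_\infty$ is the Euclidean space $\C^k$, $F:=V_\infty$ and $|F|(w):=\|F(w)\|e^{-\|w\|^2/2}$. The charts are indexed by $g\in\C^k$, with
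$$\kappa_g(w):=g+w\quad\mbox{and}\quad V^g(w):=e^{-\langle w,g\rangle-\|g\|^2/2}F(g+w).$$
Again, $V^g$ has the same law as $V_\infty$. These definitions of $|F|$ and $V^g$ make sense for any entire vector field $F$.

The following properties are direct consequences of the above formulas. They hold for $2k\leq d\leq\infty$. First,
\begin{equation} \label{eq_norm}
\|V^g(w)\|\leq e^{\|w\|^2}|F|(\kappa_g(w)).
\end{equation}
Next, if $\|a\|$ is the $\ell^2$ norm of the coefficients of $F$, the orthogonality of monomials gives
\begin{equation} \label{eq_L2}
\int_{X_d}|F|^2\leq\pi^k\|a\|^2,\qquad\mbox{and we have}\quad\Eb|F|^2=k\ \mbox{ at every point}.
\end{equation}
Finally, since $\cos t\leq e^{-t^2/2}$ on $[0,\pi/2]$, we have for $w,w'\in\B_4$
\begin{equation} \label{eq_cov}
\big\|\Eb\big(V^g(w)V^{g'}(w')^*\big)\big\|\leq C\exp\big(-\tfrac12\dist(\kappa_g(w),\kappa_{g'}(w'))^2\big).
\end{equation}

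Let $J$ be the vector space of jets of order $2k-2$ of holomorphic vector fields at a point of $\C^k$. Denote by $j_bV\in J$ the jet of $V$ at $b$. If $\gamma$ is the integral curve of $V$ with $\gamma(0)=b$, the vectors $\gamma'(0),\ldots,\gamma^{(2k-1)}(0)$ are polynomial functions of $j_bV$. Let $\Sigma\subset J$ be the algebraic set where they do not span $\C^k$.

\begin{lemma} \label{lemma_codim}
The complex codimension of $\Sigma$ is at least $k$.
\end{lemma}
\proof
The set $\{V(b)=0\}$ has codimension $k$. The vector $\gamma^{(i+1)}(0)$ is the sum of $D^iV(b)(V(b),\ldots,V(b))$ and of a function of the derivatives of lower order. So, on $\{V(b)\neq0\}$, our $2k-1$ vectors define a submersion to the space of $k\times(2k-1)$ matrices. The matrices of rank less than $k$ have codimension $k$ in this space.
\endproof

Fix a maximal $1/2$-separated subset $\Lambda$ of $X_d$. For each $p\in\Lambda$, choose one of the above charts with center $p$ and write $\kappa_p$, $V^p$ for $\kappa_g$, $V^g$. The {\it cell} of $p$ is the open set $D_p:=\kappa_p(\B_1)$. It contains $B(p,1/2)$ and is contained in $B(p,1)$, so the cells cover $X_d$. A ball of radius $t$ contains at most $C(1+t)^{2k}$ points of $\Lambda$, and $\#\Lambda\leq Cd^k$.

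Given $M>1$ and $0<\rho<1$, we say that $p$ and its cell are {\it good} if
$$\sup_{\B_4}\|V^p\|\leq M\qquad\mbox{and}\qquad\dist(j_bV^p,\Sigma)\geq\rho\ \mbox{ for all } b\in\partial\B_1.$$
Otherwise they are {\it bad}. The second condition is only required on the boundary, so a good cell may contain singular points.

\begin{proposition} \label{prop_bad}
For every $0<\theta<1$ there are $M$ and $\rho$, depending only on $k$ and $\theta$, such that for $2k\leq d\leq\infty$ and for every finite set $S\subset\Lambda$
$$\Pb\{\mbox{all the points of } S\mbox{ are bad}\}\leq\theta^{\#S}.$$
When $d=\infty$, the same holds for the field $V_\infty+H$, if $H$ is a non-random entire vector field with $|H|\leq1$ on the balls $B(p,5)$, $p\in S$.
\end{proposition}
\proof
We first bound a joint density. By \eqref{eq_Vd}, $V_d$ is the sum of the polynomial field with components $\sum_{|\alpha|\leq2k-2}a_{j,\alpha}\gamma_{d,\alpha}w^\alpha$ and of an independent field. These $\gamma_{d,\alpha}$ are bounded from below. So the covariance matrix of $j_bV^p$ is at least $c\,{\rm id}$ for $b\in\partial\B_1$. By \eqref{eq_cov} and Cauchy's formula, the covariance between $j_bV^p$ and $j_{b'}V^{p'}$ is at most $Ce^{-\dist(p,p')^2/4}$. If $S$ is $D$-separated with $D>10$ large enough, depending only on $k$, the sum of these terms over $p'\neq p$ is less than $c/2$. Hence, for any choice of points $b_p\in\partial\B_1$, the Gaussian vector $(j_{b_p}V^p)_{p\in S}$ has covariance at least $(c/2)\,{\rm id}$, and its density is at most $C^{\#S}$. Adding $H$ only translates this vector.

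Any finite $S$ has a $D$-separated subset with at least $c\,\#S$ points. Since $\theta$ is arbitrary, we can assume that $S$ is $D$-separated. Put $n:=\#S$.

Suppose that all the points of $S$ violate the first condition. Let $Q(a)$ be the integral of $|F|^2$ on the union of the disjoint balls $B(p,5)$. By \eqref{eq_norm} and the submean inequality, $Q(a)\geq cM^2n$ for $M$ large, with or without $H$. By \eqref{eq_L2}, the eigenvalues $\lambda_i$ of the Hermitian form $Q$ satisfy $\lambda_i\leq\pi^k$ and $\sum\lambda_i\leq Cn$. Therefore
$$\Eb\, e^{Q/2\pi^k}=\prod(1-\lambda_i/2\pi^k)^{-1}\leq C^n.$$
So this event has probability at most $(Ce^{-cM^2})^n$.

Suppose now that all the points of $S$ satisfy the first condition and violate the second. Choose a $\rho$-dense subset of $\partial\B_1$ with at most $C\rho^{1-2k}$ points. The map $b\mapsto j_bV^p$ is bounded by $CM$ and is $CM$-Lipschitz on $\B_2$. So there is a point $b_p$ in this subset such that $j_{b_p}V^p$ has norm at most $CM$ and is within $CM\rho$ of $\Sigma$. By Lemma \ref{lemma_codim}, the set of such jets has volume at most $C_M\rho^{2k}$, where $C_M$ depends on $k$ and $M$. Summing over the choices of the $b_p$ and increasing $C_M$, we bound the probability of this event by $(C_M\rho)^n$.

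If all the points of $S$ are bad, one of these two events occurs for a subset of $S$ with at least $n/2$ points. There are at most $2^n$ subsets. It is enough to take $M$ large and then $\rho$ small.
\endproof

A subset of $\Lambda$ is {\it connected} if the union of its cells is connected. A {\it cluster} is a maximal connected set of bad points. Each cell meets a bounded number of cells. So there is $K_0$, depending only on $k$, such that a given point belongs to at most $K_0^n$ connected sets of cardinality $n$.

From now on we fix $\theta\leq e^{-3}/K_0$, small enough also for Lemma \ref{lemma_sparse} below, and the corresponding $M,\rho$. These numbers depend only on $k$. For $p\in\Lambda$ and $n>0$, we get
\begin{equation} \label{eq_cluster}
\Pb\{p\mbox{ belongs to a connected set of at least } n\mbox{ bad points}\}\leq e^{-3n}.
\end{equation}

We will use good cells through the next lemma, where $V^if$ is the result of applying $i$ times the derivation $V$ to a function $f$.

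\begin{lemma} \label{lemma_good}
There is $0<\delta<1$, depending only on $k$, with the following properties. Let $p$ be good, $V:=V^p$, and let $f$ be a linear form of norm $1$ on $\C^k$. Then
\begin{enumerate}
\item $\sum_{i=1}^{2k-1}|V^if|^2\geq\delta$ on the shell $\{1\leq\|w\|\leq1+\delta\}$;
\item each $b\in\partial\B_1$ is a regular point, and its leaf contains a point $w\in\B_2$ with $\Re f(w-b)\leq-\delta$.
\end{enumerate}
\end{lemma}
\proof
On a thin enough shell, the jets of $V$ have norm at most $CM$ and are at distance at least $\rho/2$ from $\Sigma$. Such jets form a compact set. Since $V^if(b)=f(\gamma^{(i)}(0))$, the sum in (1) is bounded from below there by a constant $\delta_0>0$. In particular, $V(b)\neq0$ for $b\in\partial\B_1$.

The integral curve $\gamma$ through $b$ is defined for $|t|<1/M$, with values in $\B_2$. If $\Re f(\gamma(t)-b)>-\delta$ on this disc, the Borel-Carath\'eodory inequality gives $|V^if(b)|\leq2\delta\, i!\,M^i$ for $i\geq1$. This is impossible when $\delta$ is small enough in terms of $\delta_0$ and $M$.
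\endproof

\section{Distance from a point to a leaf} \label{section_distance}

We show here that a leaf can stay far from a point only because of a large cluster. The following statement is deterministic and applies to all the leaves at the same time.

\begin{proposition} \label{prop_distance}
There are $c_0,s_0>0$, depending only on $k$, with the following property. Consider any field $F$ on $X_d$, $2k\leq d\leq\infty$, with discrete singular set. Let $L$ be a leaf, $z$ a point and $s:=\dist(z,L)$. If $s_0\leq s\leq\sqrt d/10$, then $B(z,2s)$ contains a connected set of at least $c_0\sqrt s$ bad points.
\end{proposition}
\proof
We will take $c_0$ small and $s_0$ large. Assume that the conclusion fails. Put $\psi:=\dist(z,\cdot)$ and choose $z_0\in\overline L$ with $\psi(z_0)=s$. The ball $\Omega:=B(z_0,s/2)$ is bounded in an affine chart. On $\Omega$, the function $\psi$ is smooth, its gradient has norm 1 and its Hessian is bounded by $C/s$. The Hessian of $\dist(z_0,\cdot)^2$ is bounded from below there by a positive constant. Hence
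$$u:=-\psi+C_1s^{-1}\dist(z_0,\cdot)^2$$
is plurisubharmonic on $\Omega$, for a constant $C_1$ depending only on $k$. All the sets used below are relatively compact in $\Omega$ when $s_0$ is large.

We claim that some good cell contains a point $z_1\in\overline L$ with $u(z_1)\geq u(z_0)$ and $\dist(z_0,z_1)\leq2c_0\sqrt s$. If $z_0$ is in a good cell, take $z_1:=z_0$. Otherwise $z_0\in D_p$ with $p$ bad. The cluster of $p$ has fewer than $c_0\sqrt s$ points: if not, it would have a connected subset with $\lceil c_0\sqrt s\,\rceil$ points containing $p$, and this subset would lie in $B(z,2s)$. So the union $U$ of the cells of this cluster has diameter at most $2c_0\sqrt s$. Lemma \ref{lemma_max} gives $z_1\in\overline L\cap\partial U$ with $u(z_1)\geq u(z_0)$. A bad cell containing $z_1$ would meet $U$ and so would be contained in $U$. Therefore $z_1$ is in a good cell, as claimed.

Let $D_q$ be this good cell. Lemma \ref{lemma_max}, applied to $D_q$, gives a point $z_2=\kappa_q(b)\in\overline L$ with $b\in\partial\B_1$ and $u(z_2)\geq u(z_0)$. Thus
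$$\psi(z_2)\leq s+C_1s^{-1}(2c_0\sqrt s+2)^2\leq s+8C_1c_0^2+8C_1/s.$$
In the chart $\kappa_q$, the metric on $\B_2$ is $O(1/d)$-close to the Euclidean one, together with its first derivatives, and $d\geq100s^2$. So
$$\psi(\kappa_q(w))=\psi(z_2)+\lambda\,\Re f(w-b)+O(1/s)\quad\mbox{for } w\in\B_2,$$
where $\lambda\geq1/2$ and $f$ is a linear form of norm 1. By Lemma \ref{lemma_good}, $z_2$ is regular and its leaf contains a point where
$$\psi\leq s+8C_1c_0^2+C/s-\delta/2.$$
This is less than $s$ for $c_0$ small and $s_0$ large. But the leaf of $z_2$ is contained in $\overline L$, a contradiction.
\endproof

We deduce one consequence in $\C^k$ and one in $\P^k$.

\begin{corollary} \label{cor_entire}
Almost surely, the zeros of $V_\infty$ are isolated and every leaf $L$ of $V_\infty$ satisfies $\dist(z,L)=o(\|z\|)$ as $z\to\infty$. Moreover, a given sphere almost surely contains no zero of $V_\infty$.
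\end{corollary}
\proof
The Gaussian vector $V_\infty(0)$ is independent of the map $V_\infty-V_\infty(0)$. The critical values of this map form a null set, and so does the image of a sphere. This gives both assertions on the zeros.

By \eqref{eq_cluster}, the probability that $\B_t$ contains a connected set of at least $k\log t$ bad points is $O(t^{-k})$. By the Borel-Cantelli lemma, almost surely this happens for only finitely many integers $t$. Now let $L$ be any leaf. For $z$ large, $s:=\dist(z,L)\leq2\|z\|$, so $B(z,2s)\subset\B_{5\|z\|}$. Proposition \ref{prop_distance} gives $s=O(\log^2\|z\|)$.
\endproof

\begin{corollary} \label{cor_projective}
For every $\eta>0$, there are $r,c>0$ such that the following holds for $d$ finite and large, with probability at least $1-\exp(-cd^{1/4})$. There is a set $Y\subset X_d$ with $\vol(Y)<\eta$ such that for $z\not\in Y$, the ball $B(z,r)$ meets all the leaves.
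\end{corollary}
\proof
Take $r\geq s_0$ and put $n_0:=c_0\sqrt r$ and $n_1:=c_0(\sqrt d/10)^{1/2}$. By \eqref{eq_cluster}, outside an event of probability $Cd^ke^{-3n_1}$, all the clusters have fewer than $n_1$ points. Assume that this is the case. For any leaf $L$, the function $\dist(\cdot,L)$ does not take the value $\sqrt d/10$, by Proposition \ref{prop_distance}. Being continuous, it is everywhere smaller than this value.

Suppose that $s:=\dist(z,L)\geq r$. Then there is a cluster $S$ with $\#S\geq c_0\sqrt s\geq n_0$ at distance less than $2s\leq2(\#S/c_0)^2$ from $z$. Hence all such points $z$ lie in a union $Y$ of balls with
$$\vol(Y)\leq C_2d^{-k}W,\qquad W:=\sum(\#S)^{4k}.$$
Here $C_2$ depends only on $k$ and the sum is over the clusters with $n_0\leq\#S<n_1$.

We estimate an exponential moment of $W$. Put $t:=n_1^{1-4k}$. For $n<n_1$, we have $tn^{4k}\leq n$ and so $\xi_n:=e^{tn^{4k}}-1\leq tn^{4k}e^n$. Expand the product $e^{tW}=\prod(1+\xi_{\#S})$. Each term corresponds to a family of disjoint connected sets whose points are all bad. So Proposition \ref{prop_bad} gives
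$$\Eb\, e^{tW}\leq\prod_S\big(1+\theta^{\#S}\xi_{\#S}\big)\leq\exp\Big(Ctd^k\sum_{n\geq n_0}n^{4k}e^{-2n}\Big),$$
where the product is now over all the connected sets with $n_0\leq\#S<n_1$. For $r$ large, the last expression is at most $\exp(\eta td^k/2C_2)$. By Markov's inequality, $W\geq\eta d^k/C_2$ has probability at most $\exp(-\eta td^k/2C_2)$. Since $n_1$ and $td^k$ are both constant multiples of $d^{1/4}$, the result follows.
\endproof

\section{Case of entire vector fields} \label{section_entire}

For a compact set $K\subset\C^k$, let $\Oc(K)$ be the set of entire vector fields which do not vanish on $K$ and have a blender whose core meets the leaf of every point of $K$. We have seen in Section \ref{section_holonomy} that $\Oc(K)$ is open for the local uniform convergence. The goal of this section is the following estimate, where the uniformity in $R$ is essential.

\begin{proposition} \label{prop_entire}
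There is $\epsilon_0>0$, depending only on $k$, such that
$$\Pb\{V_\infty\in\Oc(\partial\B_R)\}\geq\epsilon_0\quad\mbox{for every } R>0.$$
\end{proposition}

With $V_*$ as in Lemma \ref{lemma_model}, define $H_N:=e^{-Nx}V_*$ for $N\in\N$. We first prove a deterministic lemma.

\begin{lemma} \label{lemma_cross}
Let $V$ be an entire vector field and $K\subset\Pi^+$ a compact set on which $V$ does not vanish. Assume that the leaf of each point of $K$ meets $\Pi^-$. Then $V+H_N\in\Oc(K)$ for all $N$ large enough.
\end{lemma}
\proof
Put $W_N:=V+H_N$. As $N\to\infty$, we have $W_N\to V$ locally uniformly on $\Pi^+$, and $e^{Nx}W_N\to V_*$ locally uniformly on $\Pi^-$. The factor $e^{Nx}$ does not change the foliation. So, for $N$ large, $W_N$ has a blender with core $\{-1\}\times\T_1$. Fix $w_0\in K$. By compactness, it is enough to show that the leaf of $w$ for $W_N$ meets the core when $w$ is close to $w_0$ and $N$ is large.

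We first choose a place to cross the hyperplane $\{\Re x=0\}$. Let $L$ be the leaf of $w_0$ for $V$, and let $L^+$ be the component of $L\cap\Pi^+$ containing $w_0$, for the topology of the leaf. Since $L$ meets $\Pi^-$, the function $x$ is not constant on $L$ and $L^+$ has a boundary point in $L$. Near this point, $x$ is an imaginary constant plus $\zeta^n$, for some local coordinate $\zeta$ and some $n\geq1$. So $L^+$ contains one of the sectors of $\{\Re\zeta^n>0\}$. Choose $q=(x_0,y_0)$ on a side of this sector, with $\zeta\neq0$. Then $\Re x_0=0$ and $L$ is a graph $y=\phi(x)$ near $q$. The part of this graph over $\{\Re x>0\}$ is in $L^+$.

Denote by $V^x$ and $W_N^x$ the first components of $V$ and $W_N$. The numbers $\alpha:=V^x(q)$ and $\beta:=P(x_0)$ are not zero. Choose $0<r_1<1$ such that
$$\Re(V^x/\alpha)\geq\tfrac12\quad\mbox{and}\quad\Re(P/\beta)\geq\tfrac12\quad\mbox{on}\quad\Omega:=\{|x-x_0|\leq r_1,\ \|y-y_0\|\leq r_1\}.$$
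Choose also a real number $t_N$ with $|t_N-\Im x_0|\leq2\pi/N$ such that $e^{-iNt_N}\beta/\alpha$ is real and positive. On $\Omega\cap\{\Im x=t_N\}$, the two terms of $W_N^x$ cannot cancel. More precisely, we have there
$$\Re(W_N^x/\alpha)\geq\tfrac12\big(1+|\beta/\alpha|\,e^{-N\Re x}\big),$$
while $\|W_N\|$ is bounded by a multiple of $1+e^{-N\Re x}$. So the leaves of $W_N$ satisfy $\|dy/dx\|\leq\sigma$ on this set, with $\sigma$ independent of $N$.

Fix $0<r<r_1/2$ so small that $\|\phi(x_0+r)-y_0\|+2\sigma r<r_1/2$. There is a path in $L^+$ from $w_0$ to $(x_0+r,\phi(x_0+r))$, and $W_N\to V$ near this path. So, for $w$ close to $w_0$ and $N$ large, the leaf of $w$ for $W_N$ contains a point $(r+it_N,y)$ with $\|y-\phi(x_0+r)\|<r_1/2$. Follow this leaf over the segment from $r+it_N$ to $-r+it_N$. By the bound on the slope, the path exists and stays in $\Omega$. It ends in the compact set $\Omega\cap\{\Re x=-r\}$, which does not depend on $N$. By Lemma \ref{lemma_model}(3) and the convergence $e^{Nx}W_N\to V_*$ on $\Pi^-$, the leaves of $W_N$ through this compact set all meet the core when $N$ is large.
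\endproof

\noindent
{\bf Proof of Proposition \ref{prop_entire}.}
The coefficients of $H_N$ in the basis $w^\alpha/\sqrt{\alpha!}$ have a finite $\ell^2$ norm $\|H_N\|$, because $|H_N|^2$ is integrable on $\C^k$. By the Cameron-Martin formula, the law of $V_\infty+H_N$ has a density with respect to the law of $V_\infty$, and the $L^2$ norm of this density is $e^{\|H_N\|^2}$. In particular, Corollary \ref{cor_entire} also holds for $V_\infty+H_N$.

Put $e_1:=(1,0,\ldots,0)$ and let $r\geq10s_0$ be a large number. Since $|e^{-Nx}|\leq1$ on $\Pi^+$ and $V_*$ is polynomial, we can assume that $|H_N|\leq1$ on $\{\Re x\geq r/2\}$ for all $N$.

\medskip
\noindent
{\bf Claim.} If $r$ is large enough, then for each $N$, with probability at least $3/4$, all the leaves of $V_\infty+H_N$ meet $B(re_1,r/10)$.

\medskip

Assume that a leaf $L$ avoids this ball. By Corollary \ref{cor_entire} and continuity, there is $t\geq r$ such that $\dist(te_1,L)=t/10$. By Proposition \ref{prop_distance}, $B(te_1,t/5)$ contains a connected set $S$ of at least $c_0\sqrt{t/10}$ bad points. This set lies in $\{\Re x\geq r/2+5\}$, and $\#S\geq c_0\sqrt{\|p\|/20}$ for each $p\in S$. Proposition \ref{prop_bad} applies to $V_\infty+H_N$ in this half-space. As in \eqref{eq_cluster}, the probability that such a set $S$ exists is at most
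$$\sum_{p\in\Lambda,\ \|p\|\geq r/2}\exp\big(-3c_0\sqrt{\|p\|/20}\big).$$
This is less than $1/4$ for $r$ large, independently of $N$. The claim follows.

Fix such an $r$ and put $K:=\partial B(re_1,r/10)$. By Corollary \ref{cor_entire}, applied to the points $-te_1$, almost surely all the leaves of $V_\infty$ meet $\Pi^-$. Moreover, $V_\infty$ almost surely has no zero on $K$. So Lemma \ref{lemma_cross} applies to $V_\infty$, and we can fix $N$ such that $V_\infty+H_N\in\Oc(K)$ with probability at least $3/4$.

By Lemma \ref{lemma_max}, a leaf which meets $B(re_1,r/10)$ meets $K$. Hence, with probability at least $1/2$, the field $V_\infty+H_N$ has a blender whose core meets all its leaves. For each $R$, this field almost surely has no zero on $\partial\B_R$. The Cauchy-Schwarz inequality gives
$$1/2\leq\Pb\{V_\infty+H_N\in\Oc(\partial\B_R)\}\leq e^{\|H_N\|^2}\,\Pb\{V_\infty\in\Oc(\partial\B_R)\}^{1/2}.$$
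Since $N$ does not depend on $R$, the proof is complete.
\hfill $\square$

\section{Minimality and ergodicity in projective spaces} \label{section_main}

Let $\Uc_d\subset\Fol_d$ be the set of foliations which have finitely many singular points and a blender whose core meets every leaf. We can now prove our main result.

\begin{theorem} \label{th_main}
For every $k\geq2$, the set $\Uc_d$ is open and its elements are minimal and ergodic foliations of $\P^k$. There is $c>0$, depending only on $k$, such that
$$\vol(\Fol_d\setminus\Uc_d)\leq\exp(-c\,d^{1/4})$$
for $d$ large enough.
\end{theorem}
\proof
Minimality and ergodicity are given by Proposition \ref{prop_blender}. Let $\Fc\in\Uc_d$ and let $K$ be the complement of a union of small open balls, with disjoint closures, around its singular points. If $\Fc'$ is close to $\Fc$, its singular set is contained in these balls, so it is finite. The blender persists and its core still meets the leaf of each point of $K$. By Lemma \ref{lemma_max}, every leaf of $\Fc'$ meets $K$. Hence $\Uc_d$ is open.

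We turn to the volume. Let $\epsilon_0$ be as in Proposition \ref{prop_entire}. Apply Corollary \ref{cor_projective} with $\eta:=\epsilon_0/4$ to get a radius $r$. Put $R:=2r$ and $\Oc:=\Oc(\partial\B_R)$. For an entire vector field $V$, define
$$\varphi_n(V):=\min\Big\{1,\ n\inf_{V'\not\in\Oc}\ \sup_{\B_n}\|V-V'\|\Big\}.$$
Since $\Oc$ is open, $\varphi_n$ increases to its characteristic function. Fix $n$ such that $\Eb\varphi_n(V_\infty)>\epsilon_0/2$. The numbers $r$ and $n$ depend only on $k$. Consider the following function of the coefficients of $F$, where $dg$ is the Haar probability measure:
$$\Phi(a):=\int_{U(k+1)}\varphi_n(V^g)\,dg.$$
Since $V_d\to V_\infty$ almost surely, $\Eb\Phi=\Eb\varphi_n(V_d)\geq\epsilon_0/2$ for $d$ large.

For each $w$, the point $\kappa_g(w)$ is distributed according to $\vol$. The submean inequality, \eqref{eq_norm} and \eqref{eq_L2} give
$$\int\sup_{\B_n}\|V^g\|^2\,dg\leq C\int_{\P^k}|F|^2\,d\vol\leq Cd^{-k}\|a\|^2.$$
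The field $V^g$ depends linearly on $a$, and $\varphi_n$ is $n$-Lipschitz for the sup norm on $\B_n$. It follows that $\Phi$ is $Cd^{-k/2}$-Lipschitz. By the Gaussian concentration inequality \cite{Ledoux}, a $\lambda$-Lipschitz function of $a$ is smaller than its mean minus $t$ with probability at most $e^{-t^2/\lambda^2}$. So $\Phi\geq\epsilon_0/4$ with probability at least $1-\exp(-cd^k)$.

Assume that $\Phi\geq\epsilon_0/4$, that the singular set is finite and that the conclusion of Corollary \ref{cor_projective} holds. The set of $g$ such that $V^g\in\Oc$ has measure at least $\epsilon_0/4$. The set of $g$ such that $\kappa_g(0)\in Y$ has measure less than $\epsilon_0/4$. So there is $g$ such that $V^g\in\Oc$ and all the leaves meet $B(\kappa_g(0),r)$. For $d$ large, this ball is contained in $\kappa_g(\B_R)$. By Lemma \ref{lemma_max}, all the leaves meet $\kappa_g(\partial\B_R)$. Since $V^g\in\Oc$, they all meet the core of one blender. So the foliation is in $\Uc_d$, and the estimate follows.
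\endproof

\begin{remark}\rm
When $k=2$, the set $\Fol_d\setminus\Uc_d$ has non-empty interior for every $d\geq2$, by \cite{AD,Gehlawat}. So the exceptional set cannot be replaced by a set of volume zero. The exponent $1/4$ comes from Corollary \ref{cor_projective} and we do not claim that it is optimal.
\end{remark}

\section{Distribution of harmonic currents} \label{section_current}

Let $\Fc$ be a foliation of $\P^k$ with finite singular set. By a {\it harmonic current} of $\Fc$, we mean a positive $\ddbar$-closed current $T$ of bidimension $(1,1)$ such that $T\wedge\Omega=0$ for every local holomorphic 1-form $\Omega$ which vanishes on the leaves. Its mass on a Borel set $Y$ is $\|T\|_Y:=(T\wedge\omega)(Y)$. Harmonic currents of mass 1 exist by Berndtsson-Sibony \cite{BS}. In this section, norms of forms and vectors on $\P^k$ refer to the fixed form $\omega$, while the balls $B(p,r)$ still refer to $X_d$.

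\begin{theorem} \label{th_current}
There are $A>1$, depending only on $k$, and Borel sets $\Uc_d'\subset\Uc_d$ with $\vol(\Uc_d')\to1$, which satisfy the following. Let $T_d$ be any harmonic current of mass $1$ of a foliation in $\Uc_d'$, and let $T$ be a limit of the $T_d$ along a sequence of degrees going to infinity. Then
$$A^{-1}\vol(Y)^A\leq\|T\|_Y\leq A\,\vol(Y)^{1/2k}$$
for every Borel set $Y\subset\P^k$. Moreover, for every continuous $(1,0)$-form $\alpha$,
\begin{equation} \label{eq_elliptic}
\langle T,i\alpha\wedge\overline\alpha\rangle\geq A^{-1}\int|\alpha|^2\,T\wedge\omega.
\end{equation}
\end{theorem}

The currents $T_d$ have rank one, since they are directed by foliations. The inequality \eqref{eq_elliptic} says that their limits are uniformly positive in all directions. We will prove this first and deduce the other assertion from the theory of elliptic equations.

Recall Skoda's theorem \cite{Skoda}: if $T$ is a positive $\ddbar$-closed current of bidimension $(1,1)$ on $\C^k$, then $r^{-2}\int_{\B_r}T\wedge i\ddbar\|w\|^2$ increases with $r$. In particular, $T$ has no mass on finite sets. For such a current on $\P^k$, the measure $\mu:=T\wedge\omega$ therefore satisfies
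\begin{equation} \label{eq_skoda}
\mu(B(p,r))\leq C(r/r')^2\mu(B(p,r'))\quad\mbox{for}\quad0<r\leq r'\leq\sqrt d.
\end{equation}
The first lemma deals with good cells and the second one with bad cells.

\begin{lemma} \label{lemma_local}
Let $p$ be good and $V:=V^p$. Let $T$ be a harmonic current, read in the chart $\kappa_p$. Put $\nu:=T\wedge i\ddbar\|w\|^2$ and $v:=V/\|V\|$. Then for every linear form $f$ of norm $1$
$$\nu(\B_1)\leq C\int_{\B_3}|f(v)|^2\,d\nu.$$
\end{lemma}
\proof
Since $T$ is directed by $V$, we have $T\wedge i\alpha\wedge\overline\alpha=|\alpha(v)|^2\nu$ for every $(1,0)$-form $\alpha$. Let $\chi$ be a cut-off function equal to 1 near $\overline\B_1$ and supported in $\B_{1+\delta}$. The identity $\langle T,i\ddbar(\chi\|w\|^2)\rangle=0$ and Lemma \ref{lemma_good}(1) give
$$\nu(\B_1)\leq C\nu(\B_{1+\delta}\setminus\B_1)\leq C\sum_{i=1}^{2k-1}\int_{\B_2}|V^if|^2\,d\nu.$$

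Now let $u$ be holomorphic and $2\leq r'<r\leq3$. Let $\chi$ be a cut-off function equal to 1 on $\B_{r'}$ and supported in $\B_r$. Expanding $\langle T,i\ddbar(\chi^2|u|^2)\rangle=0$, we get
$$\int\chi^2|du(v)|^2\,d\nu\leq C'\int_{\B_r}\big(\chi|du(v)|\,|u|+|u|^2\big)\,d\nu,$$
where $C'$ depends on $r$ and $r'$. Since $|Vu|\leq M|du(v)|$, the Cauchy-Schwarz inequality implies that $\int_{\B_{r'}}|Vu|^2d\nu$ is bounded by a constant times $\int_{\B_r}|u|^2d\nu$. Apply this to $u=Vf,\ldots,V^{2k-2}f$, with fixed radii decreasing from 3 to 2. Each term of the above sum is then bounded by $C\int_{\B_3}|Vf|^2d\nu$, and $|Vf|\leq M|f(v)|$.
\endproof

\begin{lemma} \label{lemma_sparse}
Assume that $\theta$ is small enough in terms of $k$. For $d$ large, the following holds on a closed set of coefficients $a$ of probability at least $1-C/d$. Let $\Omega$ be the union of the bad cells. Let $T$ be a positive $\ddbar$-closed current of bidimension $(1,1)$ and mass $1$, and $\mu:=T\wedge\omega$. Then for every continuous function $\chi\geq0$
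$$\int_\Omega\chi\,d\mu\leq\frac12\int\chi\,d\mu+{\rm osc}_d(\chi),$$
where ${\rm osc}_d(\chi)$ is the maximum of $|\chi(z)-\chi(z')|$ for $z,z'$ at distance at most $d^{1/4}$ in $X_d$.
\end{lemma}
\proof
We split the bad points into well separated islands of increasing sizes. This device is known in probability and goes back to G\'acs, see \cite{DRS}. Put $R_0:=1$ and $R_{j+1}:=A_02^jR_j$, where $A_0\geq16$ will depend only on the constant in \eqref{eq_skoda}. Let $Z_0$ be the set of bad points and
$$Z_{j+1}:=\big\{p\in Z_j:\ R_j\leq\dist(p,p')\leq R_{j+1}/4\mbox{ for some } p'\in Z_j\big\}.$$

We first show that $Z_j$ soon becomes empty. Define non-random families $\Wc_j(p)$ of subsets of $\Lambda$ as follows. The only member of $\Wc_0(p)$ is $\{p\}$. The members of $\Wc_{j+1}(p)$ are the sets $S\cup S'$ with $S\in\Wc_j(p)$, $S'\in\Wc_j(p')$ and $R_j\leq\dist(p,p')\leq R_{j+1}/4$. By induction, each member of $\Wc_j(p)$ lies in $B(p,R_j/2)$ and has exactly $2^j$ points. If $p\in Z_j$, one of these members consists of bad points.

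The numbers $N_j:=\max_p\#\Wc_j(p)$ satisfy $N_{j+1}\leq CR_{j+1}^{2k}N_j^2$. Since $\log R_j=O(j^2)$, we get $N_j\leq K_1^{2^j}$ with $K_1$ depending only on $k$ and $A_0$. We require that $\theta\leq1/(2K_1)$. By Proposition \ref{prop_bad},
$$\Pb\{Z_j\neq\varnothing\}\leq Cd^k2^{-2^j}.$$
Let $n$ be the smallest integer with $2^n\geq(k+1)\log_2d$. Then $Z_n=\varnothing$ with probability at least $1-C/d$. This is a closed condition on $a$, because being good is one. We also have $\log R_n=O((\log\log d)^2)$, so $R_n\leq d^{1/4}$ for $d$ large.

Assume that $Z_n=\varnothing$ and let $j<n$. Choose a maximal $R_j$-separated subset $S_j$ of $Z_j\setminus Z_{j+1}$. The balls $B(p,2R_j)$, $p\in S_j$, cover the cells of $Z_j\setminus Z_{j+1}$. By the definition of $Z_{j+1}$, the larger balls $B(p,R_{j+1}/8)$ are pairwise disjoint. Using \eqref{eq_skoda}, we obtain
$$\sum_{p\in S_j}\int_{B(p,2R_j)}\chi\,d\mu\leq\frac C{A_0^24^j}\sum_{p\in S_j}\int_{B(p,R_{j+1}/8)}\big(\chi+{\rm osc}_d(\chi)\big)d\mu\leq\frac C{A_0^24^j}\Big(\int\chi\,d\mu+{\rm osc}_d(\chi)\Big).$$
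It remains to sum over $j$, with $A_0$ chosen large enough.
\endproof

We will use the following result. The first inequality is due to Fabes-Stroock \cite{FabesStroock}. The second assertion follows from it by the theory of $A_\infty$ weights, see Coifman-Fefferman \cite{CF}. Here $|\cdot|$ is the Lebesgue measure.

\begin{theorem}[Fabes-Stroock] \label{th_fs}
Let $(b_{jl})$ be a smooth real symmetric matrix function on a domain of $\R^n$, with eigenvalues in $[\lambda,1/\lambda]$ for some $\lambda>0$. Let $u>0$ be a smooth solution of $\sum\partial_j\partial_l(b_{jl}u)=0$. Let $B$ be a ball such that the concentric ball $10B$ is in the domain. Then
$$\Big(\frac1{|B|}\int_Bu^{n/(n-1)}\Big)^{(n-1)/n}\leq\frac{C_0}{|B|}\int_Bu,$$
where $C_0$ depends only on $n$ and $\lambda$. Moreover, for every Borel set $Y\subset B$,
$$C_0^{-1}\Big(\frac{|Y|}{|B|}\Big)^{C_0}\int_Bu\leq\int_Yu\leq C_0\Big(\frac{|Y|}{|B|}\Big)^{1/n}\int_Bu.$$
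\end{theorem}

\noindent
{\bf Proof of Theorem \ref{th_current}.}
Let $\Uc_d'$ be the set of foliations in $\Uc_d$ which can be defined by coefficients $a$ in the closed set of Lemma \ref{lemma_sparse}. It is a Borel set, and its volume tends to 1 by that lemma and Theorem \ref{th_main}. We use such coefficients to define the good and bad cells. Put $\mu_d:=T_d\wedge\omega$ and let $v$ denote a unit vector tangent to the foliation.

Fix a continuous $(1,0)$-form $\alpha$. As $d\to\infty$, the diameter of $\kappa_p(\B_3)$ with respect to $\omega$ tends to 0. On this set, up to errors which tend to 0 uniformly in $p$, the form $\alpha$ has constant coefficients and the metric is a constant multiple of the Euclidean one. So Lemma \ref{lemma_local} gives, for $p$ good,
$$\int_{D_p}|\alpha|^2\,d\mu_d\leq C\int_{\kappa_p(\B_3)}\big(|\alpha(v)|^2+o(1)\big)\,d\mu_d.$$
The sets $\kappa_p(\B_3)$ have bounded overlap. Sum over the good points and apply Lemma \ref{lemma_sparse} to $\chi:=|\alpha|^2$. Since ${\rm osc}_d(\chi)\to0$, we get
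$$\frac12\int|\alpha|^2\,d\mu_d\leq C\langle T_d,i\alpha\wedge\overline\alpha\rangle+o(1).$$
This proves \eqref{eq_elliptic}.

Consider an affine chart $z\mapsto[g(1,z)]$ with $g\in U(k+1)$, and work on $\{\|z\|<20\}$. Define the measures $T_{jl}:=T\wedge idz_j\wedge d\overline z_l$ and $\nu:=\sum T_{jj}$. The measure $\nu$ is comparable to $T\wedge\omega$. The equation $\ddbar T=0$ and \eqref{eq_elliptic} give
$$\sum_{j,l}\frac{\partial^2T_{jl}}{\partial z_j\partial\overline z_l}=0\qquad\mbox{and}\qquad c\|\xi\|^2\nu\leq\sum_{j,l}\xi_j\overline\xi_lT_{jl}\leq\|\xi\|^2\nu\quad\mbox{for }\xi\in\C^k.$$
Convolve the matrix $(T_{jl})$ with a smooth probability density supported in $\B_\epsilon$, and add $\epsilon$ times the identity matrix. Both properties are preserved. So the trace $u_\epsilon>0$ of the new matrix satisfies an equation as in Theorem \ref{th_fs}, with $n=2k$ and with $\lambda$ depending only on $k$.

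Apply that theorem to $B:=\{\|z\|<1\}$. The functions $u_\epsilon$ are bounded in $L^{n/(n-1)}(B)$, so they converge weakly in this space to a density for $\nu$. Therefore, for every Borel set $Y\subset B$,
$$c\,\vol(Y)^{C_0}\|T\|_B\leq\|T\|_Y\leq C\,\vol(Y)^{1/2k}\|T\|_B.$$
Fix a finite covering of $\P^k$ by such balls $B$. The first inequality shows that two overlapping balls have comparable masses. Since $\P^k$ is connected and $T$ has mass 1, we have $c\leq\|T\|_B\leq1$ for all of them. Any Borel set has a fixed fraction of its volume in one of these balls. The theorem follows.
\hfill $\square$

\bigskip

We end with the averages along the leaves studied in \cite{FS1,DNS1}. Let $\phi:\D\to L$ be a universal covering map from the unit disc onto a hyperbolic leaf. For $0<r<1$, let $\tau_{\phi,r}$ be the current $\phi_*(\log^+\frac r{|\zeta|})$ divided by its mass. When $d\geq2$ and the singularities are non-degenerate, which is the case outside a proper algebraic subset of $\Fol_d$, all the leaves are hyperbolic \cite{LinsNeto}.

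\begin{corollary} \label{cor_average}
For $\Fc\in\Uc_d$, every non-zero harmonic current has support $\P^k$, and $\liminf_{r\to1}\|\tau_{\phi,r}\|_U>0$ for every $\phi$ and every non-empty open set $U$. If $U$ is a ball of $\P^k$ and $d$ is large enough in terms of $U$, then
$$(2A)^{-1}\vol(U)^A\leq\liminf_{r\to1}\|\tau_{\phi,r}\|_U\leq\limsup_{r\to1}\|\tau_{\phi,r}\|_U\leq2A\,\vol(U)^{1/2k}$$
for every $\Fc\in\Uc_d'$ and every $\phi$.
\end{corollary}
\proof
In a flow box, a harmonic current is an average of plaques weighted by positive harmonic functions \cite[Prop. 2.3]{DNS1}. So the regular part of its support is a non-empty union of leaves. By minimality, the support is $\P^k$.

The mass of $\phi_*(\log^+\frac r{|\zeta|})$ tends to infinity as $r\to1$, see \cite{FS1}. Here is the argument. If the mass were bounded, $\phi$ would have bounded Nevanlinna characteristic and so would have radial limits almost everywhere. Such a limit cannot be a regular point: the end of the path would lie in one plaque and its lift would converge in $\D$. So the limit would be the same singular point on a set of positive measure, and $\phi$ would be constant.

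On the other hand, the mass of $i\ddbar\phi_*(\log^+\frac r{|\zeta|})$ is bounded. So all the limit values of $\tau_{\phi,r}$ are harmonic currents of mass 1, and the first assertion follows. Finally, let $U$ be a ball. By Theorem \ref{th_current} and compactness, for $d$ large, every harmonic current $T$ of mass 1 of a foliation in $\Uc_d'$ satisfies $\|T\|_U\geq(2A)^{-1}\vol(U)^A$ and $\|T\|_{\overline U}\leq2A\,\vol(U)^{1/2k}$. This gives the last assertion.
\endproof

\begin{remark}\rm
The limit $d\to\infty$ is needed for the absolute continuity in Theorem \ref{th_current}. When $k=2$ and the foliation is generic, each measure $T_d\wedge\omega$ is singular with respect to the volume \cite{DDK}. It is natural to expect that $T_d$ converges to a multiple of $\omega^{k-1}$, but the above method does not give this.
\end{remark}

\small
\begin{thebibliography}{99}

\bibitem{AD} Alvarez A., Deroin B., Stabilit\'e structurelle du feuilletage de Jouanolou de degr\'e 2, arXiv:2303.09313.

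\bibitem{BS} Berndtsson B., Sibony N., The $\overline\partial$-equation on a positive current, {\it Invent. Math.} {\bf 147} (2002).

\bibitem{BSZ} Bleher P., Shiffman B., Zelditch S., Universality and scaling of correlations between zeros on complex manifolds, {\it Invent. Math.} {\bf 142} (2000).

\bibitem{BonattiDiaz} Bonatti C., D\'iaz L.J., Persistent nonhyperbolic transitive diffeomorphisms, {\it Ann. of Math.} {\bf 143} (1996).

\bibitem{CLS} Camacho C., Lins Neto A., Sad P., Minimal sets of foliations on complex projective spaces, {\it Publ. Math. IH\'ES} {\bf 68} (1988).

\bibitem{CF} Coifman R., Fefferman C., Weighted norm inequalities for maximal functions and singular integrals, {\it Studia Math.} {\bf 51} (1974).

\bibitem{DDK} Deroin B., Dupont C., Kleptsyn V., The dimension of harmonic currents on foliated complex surfaces, arXiv:2503.09152.

\bibitem{DNS1} Dinh T.-C., Nguy\^en V.-A., Sibony N., Heat equation and ergodic theorems for Riemann surface laminations, {\it Math. Ann.} {\bf 354} (2012).

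\bibitem{DNS2} Dinh T.-C., Nguy\^en V.-A., Sibony N., Unique ergodicity for foliations on compact K\"ahler surfaces, {\it Duke Math. J.} {\bf 171} (2022).

\bibitem{DS} Dinh T.-C., Sibony N., Some open problems on holomorphic foliation theory, arXiv:1807.05640.

\bibitem{DRS} Durand B., Romashchenko A., Shen A., Fixed-point tile sets and their applications, {\it J. Comput. System Sci.} {\bf 78} (2012).

\bibitem{FabesStroock} Fabes E.B., Stroock D.W., The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations, {\it Duke Math. J.} {\bf 51} (1984).

\bibitem{FS1} Forn\ae ss J.E., Sibony N., Harmonic currents of finite energy and laminations, {\it Geom. Funct. Anal.} {\bf 15} (2005).

\bibitem{FS2} Forn\ae ss J.E., Sibony N., Unique ergodicity of harmonic currents on singular foliations of $\P^2$, {\it Geom. Funct. Anal.} {\bf 19} (2010).

\bibitem{GW} Gayet D., Welschinger J.-Y., Lower estimates for the expected Betti numbers of random real hypersurfaces, {\it J. London Math. Soc.} {\bf 90} (2014).

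\bibitem{Gehlawat} Gehlawat S., Structural stability of the Jouanolou foliations in every degree, arXiv:2609.35597.

\bibitem{GK} Golenishcheva-Kutuzova T., Kleptsyn V., Minimality and ergodicity of a generic analytic foliation of $\C^2$, {\it Ergodic Theory Dynam. Systems} {\bf 28} (2008).

\bibitem{HV} Hudai-Verenov M.G., A property of the solutions of a differential equation, {\it Mat. Sb.} {\bf 56} (1962).

\bibitem{Ilyashenko} Ilyashenko Yu., Topology of phase portraits of analytic differential equations on a complex projective plane, {\it Trudy Sem. Petrovsk.} {\bf 4} (1978).

\bibitem{LY} Lasota A., Yorke J.A., On the existence of invariant measures for piecewise monotonic transformations, {\it Trans. Amer. Math. Soc.} {\bf 186} (1973).

\bibitem{Ledoux} Ledoux M., {\it The concentration of measure phenomenon}, Amer. Math. Soc., 2001.

\bibitem{Lequen} Lequen F., Unique ergodicity for singular holomorphic foliations of $\P^3(\C)$ with an invariant plane, arXiv:2212.01531.

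\bibitem{LinsNeto} Lins Neto A., Uniformization and the Poincar\'e metric on the leaves of a foliation by curves, {\it Bol. Soc. Brasil. Mat.} {\bf 31} (2000).

\bibitem{LR} Loray F., Rebelo J.C., Minimal, rigid foliations by curves on $\C\P^n$, {\it J. Eur. Math. Soc.} {\bf 5} (2003).

\bibitem{NS} Nazarov F., Sodin M., On the number of nodal domains of random spherical harmonics, {\it Amer. J. Math.} {\bf 131} (2009).

\bibitem{Skoda} Skoda H., Prolongement des courants, positifs, ferm\'es de masse finie, {\it Invent. Math.} {\bf 66} (1982).

\end{thebibliography}

\end{document}
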